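\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bD{\mathbb{D}}
\newcommand\bG{\mathbb{G}}
\newcommand\bL{\mathbb{L}}
\newcommand\bT{\mathbb{T}}
\newcommand\bV{\mathbb{V}}
\newcommand\cB{\mathcal{B}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\g{\mathfrak{g}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\co{\colon}
\newcommand\Oi{\Omega^{\infty}}
\newcommand\ext{{\textstyle\bigwedge}}
\newcommand\nondeg{\mathrm{nondeg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\map}{map}
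\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\CoS}{CoS}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PreSp}{PreSp}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We define $n$-shifted Poisson structures over any animated commutative ring, and prove that the non-degenerate ones are equivalent to $n$-shifted symplectic structures in every characteristic. The result holds for derived Artin stacks locally of finite presentation, and more generally for prestacks with deformation theory and perfect cotangent complex.
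\end{abstract}

\title{Shifted Poisson and symplectic structures over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Shifted symplectic structures were defined in \cite{PTVV}. Pridham \cite{Pri} and Calaque--Pantev--To\"en--Vaqui\'e--Vezzosi \cite{CPTVV} proved that on a derived Artin stack they are equivalent to non-degenerate shifted Poisson structures. The comparison has since been extended to Lagrangians (see \cite{MS}). Tomi\'c \cite{Tom1,Tom2} has extended it to prestacks, and has identified arbitrary Poisson structures with Lagrangian thickenings. All of these results need a base containing $\Q$. Shifted symplectic structures make sense over any ring (see for instance \cite{Fu2}), but we know of no earlier comparison with Poisson structures in positive or mixed characteristic.

We remove the hypothesis on the base, without inverting any prime. The first obstacle is the definition. In characteristic $0$, a shifted Poisson structure is a Maurer--Cartan element in a differential graded Lie algebra of polyvectors, built from a CDGA model. Over $\Z$, CDGAs do not model derived rings and DGLAs do not model deformation problems. We therefore use the group whose Lie algebra the polyvectors ought to be.

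Let $H$ be the graded circle, whose graded representations are graded mixed complexes. Let $\cG$ be the group of automorphisms of $T^*[n-1]X$ which preserve the Liouville form up to a specified exact form. We define the space of $n$-shifted Poisson structures to be the space
\[
 \cP(X,n):=\Hom^{\gr}(H,\cG)
\]
of $\bG_m$-equivariant homomorphisms. This is an integral form of the familiar description of a Poisson structure as a homological Hamiltonian vector field, as in \cite{Roy}.

Now let $R$ be any animated ring and $n$ any integer. Let $X$ be a derived Artin stack locally of finite presentation over $R$, or any prestack with deformation theory and perfect cotangent complex. Our results are these:
\begin{enumerate}
\item There is a canonical equivalence (Theorem \ref{main})
\[
 \Sp(X,n)\simeq \cP(X,n)^{\nondeg}.
\]
\item The space $\cP(X,n)$ is governed by polyvectors. It is the limit of a tower of principal fibrations with layers $\map(\mathbf{L}\mathrm{Sym}^p(\bL_X[n+1]),\cO_X[n+2])$ for $p\ge 2$ (Theorem \ref{tower}).
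\item The definition extends the existing ones, degenerate structures included. For $n=0$ it gives the usual Poisson brackets on a smooth scheme over any ring (Proposition \ref{classical}). In characteristic $0$ it gives the space of \cite{Pri} on finitely generated derived affines (Proposition \ref{affine}), and the space of \cite{CPTVV} on derived Artin stacks over a field (Proposition \ref{stacks}).
\end{enumerate}

Away from characteristic $0$ there is a second notion of closed form, based on infinitesimal rather than de Rham cohomology. We prove (1) and (2) for it at the same time, with divided powers in place of symmetric powers. The two theories differ (Example \ref{different}).

The proof of (1) realises Poisson structures and pre-symplectic structures as unions of components in a single space of isotropic foliations. The idea that a Poisson structure is a Lagrangian map to a formal leaf space, non-degenerate when that space is the de Rham stack, goes back to unpublished work of Costello and Rozenblyum in characteristic $0$; see \cite{Saf,Cal,Tom1}. Graded circles are due to \cite{MRT,Rak,TV}. What makes the argument work integrally is that one-forms modulo exact forms carry all the information needed. Both Cartan's formula (Lemma \ref{cartan}) and the passage to closed two-forms (Proposition \ref{key}) then hold without denominators.

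Section \ref{circlesn} develops the calculus of graded prestacks. Section \ref{mainsn} constructs the obstruction tower and proves the equivalence. Section \ref{compsn} contains the comparisons in (3). Of these, only Proposition \ref{stacks} relies on \cite{Tom2} and on formal integration of foliations, and nothing else depends on it.

\tableofcontents

\section{Graded circles and linear prestacks}\label{circlesn}

Fix an animated (i.e.\ simplicial) commutative ring $R$. A prestack is a functor from animated $R$-algebras to spaces, and we enlarge the universe when necessary. All constructions are derived. An element of a complex $M$ means a point of $\Oi M$. We omit pullbacks of quasi-coherent complexes from the notation.

A quasi-coherent complex is \emph{almost connective} if it is homologically bounded below on each affine. A prestack $Y$ has \emph{deformation theory} if it has an (almost connective) cotangent complex $\bL_Y$ over $R$, and preserves fibre products of rings along maps which are surjective on $\pi_0$ with nilpotent kernel. Derived Artin stacks have deformation theory.

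Write $S^p$, $\ext^p$, $\CoS^p$ for derived symmetric, exterior and divided powers. We use the following standard properties (\cite[\S 3]{BM}, \cite[\S 4]{Rak}). The functor $S^p$ preserves sifted colimits and is $p$-excisive. Any $p$-excisive functor of stable $\infty$-categories preserves finite totalisations and finite geometric realisations. A triangle $N'\to N\to N''$ gives a finite filtration of $S^pN$ with pieces $S^aN'\ten S^{p-a}N''$. Finally, $S^p(N[1])\simeq(\ext^pN)[p]$ and $S^p(N[2])\simeq(\CoS^pN)[2p]$.

We often \emph{reduce to polynomial rings}. A functor of a base ring, an algebra and a connective module which preserves sifted colimits is left Kan extended from polynomial extensions of polynomial rings over $\Z$, with finite free modules. Transformations out of it are therefore determined on those objects. If there the source is connective and the target discrete, up to a common shift, then a transformation is determined up to unique homotopy by its effect on homotopy groups.

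\subsection{Linear prestacks}

A \emph{graded prestack} is a prestack with a $\bG_m$-action. For an equivariant quasi-coherent complex $M$ on such a $Y$, write $\Gamma(Y,M)_p$ for the equivariant sections of weight $p$, and $\Gamma(Y,M)$ for the resulting graded complex. Each $\Gamma(-,M)_p$ sends colimits to limits.

\begin{definition}
For $N$ almost connective on a prestack $Y$, let $\bV(N)\to Y$ be the prestack whose fibre over $y\in Y(C)$ is $\map_C(y^*N,C)$. We grade it by giving $N$ weight $1$.
\end{definition}

If $Y$ has deformation theory then so does $W=\bV(N)$, and $\bL_{W/Y}$ is $N$ in weight $1$. For results close to the next two lemmas, see \cite{Mon} and \cite{CS} respectively.

\begin{lemma}\label{functions}
For $M$ quasi-coherent on $Y$, we have $\Gamma(\bV(N),M)_p\simeq\Gamma(Y,S^pN\ten M)$ for $p\ge0$, and $\Gamma(\bV(N),M)_p=0$ for $p<0$. In particular, graded maps $\bV(N')\to\bV(N)$ over $Y$ correspond to maps $N\to N'$ when $N$ is perfect.
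\end{lemma}
\begin{proof}
The tautological map $N\to\cO_{\bV(N)}$ gives a morphism from right to left. We may assume that $Y$ is affine and $N$ is $(-k)$-connective. If $k=0$, then $\bV(N)=\Spec\bigoplus_pS^pN$ and the claim is clear.

Otherwise choose a free module $P$ and a map $P[-k]\to N$ which is surjective on $\pi_{-k}$, and let $N'$ be its cone. The spaces $\map(P[-k],C)$ are connected, so $\bV(N')\to\bV(N)$ is objectwise surjective on $\pi_0$. Hence $\bV(N)$ is the realisation of the \v Cech nerve $\bV(N^{\bullet})$, where $N^i=N'\oplus P[1-k]^{i}$ is $(1-k)$-connective. Since $N=\Tot N^{\bullet}$ is a finite totalisation, it is preserved by $S^p(-)\ten M$. The result follows by induction on $k$.
\end{proof}

\begin{lemma}\label{descent}
Let $Y=\colim_iY_i$ in prestacks, where $Y$ and all $Y_i$ have cotangent complexes. For $M$ quasi-coherent on $Y$ and $V$ perfect over $\Z$,
\[
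 \Gamma(Y,M\ten S^p(\bL_Y\ten V))\simeq\lim_i\Gamma(Y_i,M\ten S^p(\bL_{Y_i}\ten V)).
\]
Moreover $\lim_i\Gamma(Y_i,M\ten S^p(\bL_{Y_i/Y}\ten V))=0$ for $p>0$.
\end{lemma}
\begin{proof}
If $V$ is finite free, then $\bV(\bL_Y\ten V)$ is the functor $C\mapsto Y(C\oplus C\ten V^{\vee})$. This commutes with colimits in $Y$, so Lemma \ref{functions} gives the first claim. Both sides are $p$-excisive in $V$, and finite realisations and totalisations generate all perfect complexes from finite free ones, so it holds in general. The second claim follows by induction on $p$, using the filtration given by $\bL_Y\to\bL_{Y_i}\to\bL_{Y_i/Y}$.
\end{proof}

Taking summands gives the same result for $S^p(\bL\ten V)\ten\bL$. We mostly apply it to the presentation of $Y$ as the colimit of the affines mapping to it.

\subsection{One-forms modulo exact forms}

\begin{definition}
For $Y$ with a cotangent complex, set
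\[
 E(Y):=\cone\bigl(d\co\Gamma(Y,\cO)\to\Gamma(Y,\bL_Y)\bigr).
\]
Define $d\co E(Y)\to\Gamma(Y,\bL_Y\ten\bL_Y)$ by $a\,db\mapsto da\ten db-db\ten da$ on polynomial rings. Both maps $d$ extend to affines by left Kan extension, and then to $Y$ by Lemma \ref{descent}. If $Y$ is graded, these are maps of graded complexes.
\end{definition}

The tensor $d\theta$ is antisymmetric. We write $\iota_v$ for contraction of its first factor with $v$. On $W=\bV(N)$, the relative differential gives maps
\[
 \bar d\co\Gamma(Y,S^pN)\to\Gamma(Y,S^{p-1}N\ten N).
\]
For $p=1$ this is the identity, and for $p=2$ it is \emph{polarisation}.

\begin{lemma}\label{weightone}
Let $Y$ have deformation theory and let $W=\bV(N)$. The natural map $j\co\Gamma(Y,N\ten\bL_Y)=\Gamma(W,\bL_Y)_1\to E(W)_1$ is an equivalence, with inverse
\[
 c\co E(W)_1\xrightarrow{d}\Gamma(W,\bL_W\ten\bL_W)_1\to\Gamma(W,\bL_{W/Y}\ten\bL_W)_1\simeq\Gamma(Y,N\ten\bL_Y).
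\]
\end{lemma}
\begin{proof}
The last identification holds because $\Gamma(W,\bL_{W/Y}^{\ten2})_1=0$. The cone of $j$ is the cone of $\bar d\co\Gamma(W,\cO)_1\to\Gamma(W,\bL_{W/Y})_1$, which vanishes.

The composite $cj$ is natural in $(Y,N)$. By Lemma \ref{descent} it is determined by its values for $Y$ affine. By exactness in $N$, it is then determined by its values for $N$ connective, so we may reduce to polynomial rings. There $j(\xi\ten db)=\xi\,db$, and $d\xi\ten db-db\ten d\xi$ projects to $\xi\ten db$.
\end{proof}

\begin{lemma}[Cartan's formula]\label{cartan}
Let $Z$ have deformation theory, let $\theta\in E(Z)[m]$, and let $V$ be a connective perfect $\Z$-module. Let $r\co Z\by\Spec(\Z\oplus V)\to Z$ be the retraction given by $v\co\bL_Z\to\cO_Z\ten V$. Then the pullback of $\theta$ by $r$, as a form relative to $\Z\oplus V$, is
\[
 \theta+[\iota_vd\theta]\in E(Z)[m]\ten(\Z\oplus V).
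\]
This identification is natural in all the data, including the base ring.
\end{lemma}
\begin{proof}
Take an affine $U\to Z$, set $U'=U\by\Spec(\Z\oplus V)$, and give $V$ an auxiliary weight $1$. In weights $\le1$, the ring $\cO(U')$ agrees with the free $\cO(U)$-algebra on $V$. Lemma \ref{weightone} thus identifies $E(U')_1$ with $V\ten\bL_U$ by means of $j$ and $c$.

Passage to relative forms is a graded map $E(U')\to E(U)\ten(\Z\oplus V)$. Its composite with $j$ is the canonical map $V\ten\bL_U\to V\ten E(U)$. The $V$-component we seek is therefore the class of $c((r^*\theta)_1)$. This is obtained from $d(r^*\theta)=r^*d\theta$ by restricting to $U$, then projecting the first factor to $\cO_U\ten V$ and the second to $\bL_U$. On $\bL_Z$ these projections are $v$ and the restriction map, so we obtain $\iota_vd\theta|_U$. Now take the limit over $U$.
\end{proof}

\subsection{The graded circles}

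\subsubsection{Test rings}

\begin{definition}
A \emph{test ring} is a graded animated ring $\Lambda=\bigoplus_{w\ge0}\Lambda_{-w}$ with $\Lambda_0=\Z$ and each $\Lambda_{-w}$ perfect over $\Z$. It is \emph{finite} if only finitely many weights occur. Write $\Lambda_{[w]}$ for the quotient by weights $<-w$, and set $\Spf\Lambda:=\colim_w\Spec(R\ten\Lambda_{[w]})$.
\end{definition}

The functor $\Spf$ sends tensor products to products.

\begin{lemma}\label{square}
For $w\ge1$ there is a natural equivalence
\[
 \Lambda_{[w]}\simeq\Lambda_{[w-1]}\by_{\Z\oplus\Lambda_{-w}[1]}\Z.
\]
\end{lemma}
\begin{proof}
The ring $\Lambda'=(\Lambda_{[w-1]}\ten_{\Lambda_{[w]}}\Z)_{[w]}$ is $\Z$ in weight $0$, is $\Lambda_{-w}[1]$ in weight $-w$, and vanishes otherwise. It is thus the truncation of the free ring on its weight $-w$ part, which is the trivial square-zero extension. The square defining $\Lambda'$ is Cartesian in each weight.
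\end{proof}

\subsubsection{Circles and mixed complexes}

From now on we fix a sign $s=\pm1$. The choice $s=1$ gives the de Rham theory of the introduction, and $s=-1$ gives the infinitesimal theory.

\begin{definition}
Let $x$ be a primitive variable of weight $-1$, and $\Z\langle x\rangle$ its divided power algebra. Define a graded commutative group prestack by
\[
 H:=B\Spf\Z\langle x\rangle\quad(s=1),\qquad H:=\Spf(\Z\ten_{\Z[x]}\Z)\quad(s=-1),
\]
where the classifying object is formed in prestacks. Let $\bD:=\Z\oplus\Z[-s]$, with the summands in weights $0$ and $-1$.
\end{definition}

In both cases the nerve of $H$ has the form $H^j=|\Spf\Lambda^{j,\bullet}|$ for a bicosimplicial test ring. For $s=1$ we take $\Lambda^{j,i}=\Z\langle x\rangle^{\ten ij}$, and for $s=-1$ the diagram is constant in $i$. For any complex $M$,
\begin{equation}\label{tot}
 \Tot_i(M\ten\Lambda^{j,i}_{-w})\simeq M\ten(\bD^{\ten j})_{-w},\qquad
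 \Tot_{j,i}(M\ten\Lambda^{j,i}_{-w})\simeq M[-(s+1)w].
\end{equation}
Indeed, the left-hand sides are $\Hom(-,M)$ applied to realisations of the dual diagrams. For $s=1$ the graded dual of $\Z\langle x\rangle$ is a polynomial ring $\Z[\partial]$, and $\Z\ten_{\Z[\partial]}\Z=\bD^{\vee}$. This gives the first formula, which is immediate for $s=-1$. The second holds because the normalised bar complex of $\bD^{\vee}$ has a single generator in weight $w$, of homological degree $(s+1)w$.

It follows that $\Gamma(H^j\by W,M)\simeq\bD^{\ten j}\ten\Gamma(W,M)$ for any graded prestack $W$. A graded $H$-action on $W$ therefore makes $\Gamma(W,\cO)$, $\Gamma(W,\bL_W)$ and $E(W)$ into graded $\bD$-comodules, which we call \emph{mixed complexes}.

A mixed complex $M$ is modelled by complexes $(M_p,\delta)$ with square-zero maps $\epsilon\co M_p[s]\to M_{p+1}$. Its homotopy invariants of weight $p$ are
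\[
 M^H_p:=\Tot(\bD^{\ten\bullet}\ten M)_p=\Bigl(\prod_{q\ge p}M_q[-(s+1)(q-p)],\ \delta+\epsilon\Bigr).
\]
For a cofree comodule, $(\bD\ten Q)^H_p\simeq Q_p$.

\subsubsection{Loop spaces}

Write $Y^H$ for the mapping prestack, with its translation action of $H$. For $s=1$, compare the next lemma with \cite[\S 4]{Mun}.

\begin{lemma}\label{loops}
If $Y$ has deformation theory, then there is a natural graded equivalence $Y^H\simeq\bV(\bL_Y[s])$ over $Y$.
\end{lemma}
\begin{proof}
For $y\in Y(C)$, let $F(\Lambda)$ be the fibre of $Y(C\ten\Lambda)\to Y(C)$ over $y$. The fibre of $Y^H(C)$ over $y$ is $\lim_wF_w$, where $F_w=\Tot_iF(\Lambda^{1,i}_{[w]})$. Lemma \ref{square} and \eqref{tot} give fibre sequences
\[
 F_w\to F_{w-1}\to\map_C(y^*\bL_Y,C\ten\bD_{-w}[1]).
\]
Since $F_0=*$ and $\bD_{-w}=0$ for $w>1$, the limit is $F_1=\map_C(y^*\bL_Y,C[-s])$.
\end{proof}

\section{Poisson and symplectic structures over any base}\label{mainsn}

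In this section $X$ is a prestack with deformation theory whose cotangent complex is perfect, with dual $\bT_X$. Fix $n\in\Z$ and set
\[
 m:=n-s,\qquad N:=\bT_X[-m],\qquad Z:=\bV(N)=T^*[m]X.
\]

\subsection{Shifted Poisson structures}

\begin{definition}
The complex of $n$-shifted $p$-vectors is
\[
 \Pol^p(X,n):=\Gamma(Z,\cO)_p[-(s+1)p].
\]
\end{definition}

By Lemma \ref{functions} and the duality between $S^p$ and $\CoS^p$,
\[
 \Pol^p(X,n)\simeq\begin{cases}\Hom_{\cO_X}(S^p(\bL_X[n+1]),\cO_X)&s=1,\\ \Hom_{\cO_X}(\CoS^p(\bL_X[n+1]),\cO_X)&s=-1.\end{cases}
\]

The \emph{Liouville form} $\lambda\in E(Z)_1[m]$ is the image under $j$ of the identity tensor in $\Gamma(X,N\ten\bL_X)[m]$.

\begin{definition}\label{poissdef}
An \emph{$n$-shifted Poisson structure} on $X$ is a graded action of $H$ on $Z$, together with a lift of $\lambda$ to $E(Z)^H_1[m]$. The action need not commute with the projection to $X$. Write $\cP(X,n)$ for the space of these structures.
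\end{definition}

The graded group prestack $\underline{\mathrm{Aut}}(Z)$ acts on the prestack $C\mapsto\Oi E(Z_C/C)[m]$. We twist the grading of the latter so that $\lambda$ is a fixed point of $\bG_m$, and let $\cG$ be the stabiliser of $\lambda$ in $\underline{\mathrm{Aut}}(Z)$. A lift of $\lambda$ is the structure of a homotopy fixed point, so $\cP(X,n)$ is the space of graded homomorphisms $H\to\cG$.

In characteristic $0$, the next lemma is due to \cite{Cal,CS}.

\begin{lemma}\label{liouville}
The map $v\mapsto\iota_vd\lambda$ is an equivalence $\bT_Z\to\bL_Z[m]$ of weight $1$. It extends to a map of triangles whose other components are, up to sign, the canonical identifications $\bT_{Z/X}\simeq\bL_X[m]$ and $\bT_X\simeq\bL_{Z/X}[m]$.
\end{lemma}
\begin{proof}
By Lemma \ref{weightone}, $c(\lambda)$ is the identity tensor. This says that the restriction of our map to $\bT_{Z/X}$ factors through the first identification. There is thus an induced map $\bT_X\to\bL_{Z/X}[m]$ on cones. Since $\Gamma(Z,\bL_{Z/X}^{\ten2})_1=0$, that map is determined by its composite with $\bT_Z\to\bT_X$. Antisymmetry of $d\lambda$ then shows that it is the second identification, up to sign.
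\end{proof}

\subsection{The obstruction tower}

\subsubsection{Graded formal groups}

The following notion takes the place of the pro-nilpotent DGLAs in \cite[\S 1.4]{Pri}.

\begin{definition}
A \emph{graded formal group} is a functor $G$ from finite test rings to group-like $E_1$-spaces such that:
\begin{enumerate}
\item $G(\Z)=*$, and $G$ preserves the fibre products of Lemma \ref{square};
\item there are complexes $\g_w$ for $w\ge1$, with $G(\Z\oplus V)\simeq\Oi(\g_w\ten V)$ naturally in connective perfect $V$ of weight $-w$.
\end{enumerate}
Set $G^j_w:=\Tot_iG(\Lambda^{j,i}_{[w]})$ and $G^j:=\lim_wG^j_w$, and define
\[
 \MC(G):=\Tot_jBG^j,\qquad \MC_w(G):=\Tot_jBG^j_w.
\]
\end{definition}

The equivalences in (2) respect the group structures by the Eckmann--Hilton argument, since both sides preserve finite products in $V$.

\begin{lemma}\label{mclemma}
We have $\MC(G)\simeq\lim_w\MC_w(G)$ and $\MC_0(G)=*$, and there are fibre sequences
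\[
 \MC_w(G)\to\MC_{w-1}(G)\to\Oi\g_w[2-(s+1)w].
\]
If $G(\Lambda)$ is the space of pointed graded maps from $\Spf\Lambda$ to a graded group prestack $\cG'$, then $\MC(G)$ is the space of graded homomorphisms $H\to\cG'$.
\end{lemma}
\begin{proof}
We use the following observation.
\begin{itemize}
\item[$(*)$] If a map of cosimplicial spaces is levelwise an inclusion of components, and is an equivalence in level $0$, then it is an equivalence on $\Tot$.
\end{itemize}
It holds because the level $j$ part of a point of $\Tot$ is equivalent to an image of its level $0$ part.

Since $G^0=*$, we may apply $(*)$ to $BG^{\bullet}\to\lim_wBG^{\bullet}_w$, giving the first claim. Next, set $L^j=\Tot_i\Oi(\g_w\ten\Lambda^{j,i}_{-w}[2])$. Lemma \ref{square} gives fibre sequences of groups $G^j_w\to G^j_{w-1}\to\Omega L^j$, natural in $j$. Thus $BG^j_w$ is the base component of $\fib(BG^j_{w-1}\to L^j)$. Now apply $(*)$, and calculate $\Tot L^{\bullet}$ by \eqref{tot}.

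Finally, homomorphisms $H\to\cG'$ are pointed maps $BH\to B\cG'$, so they form the space $\Tot_j\map^{\gr}_*(H^j,B\cG')$. The base component of the $j$th term is $BG^j$, and $(*)$ applies again.
\end{proof}

In particular $\MC_1(G)\simeq\Oi\g_1[-s]\simeq G^1$. The map $\MC(G)\to\MC_1(G)$ sends a homomorphism to its underlying pointed map.

\subsubsection{Hamiltonians}

\begin{proposition}\label{lie}
The functor $G(\Lambda):=\map^{\gr}_*(\Spf\Lambda,\cG)$ is a graded formal group, with $\g_w=\Gamma(Z,\cO)_{w+1}[m]$. A function $h$ acts on $Z$ through the vector field $v_h$ determined by $\iota_{v_h}d\lambda=-dh$.
\end{proposition}
\begin{proof}
Let $A(\Lambda)$ be the monoid of graded endomorphisms of $Z\by\Spf\Lambda$ over $\Lambda$ extending the identity of $Z$. This is a space of graded maps $Z\by\Spf\Lambda\to Z$. Write the source $Z$ as a colimit of affines, and use the deformation theory of the target. We find that $A$ preserves the fibre products of Lemma \ref{square}, and that
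\[
 A(\Z\oplus V)\simeq\Oi(\Gamma(Z,\bT_Z)_w\ten V)
\]
for $V$ of weight $-w$. The monoid $A(\Z\oplus V)=\Omega A(\Z\oplus V[1])$ is group-like, so by induction every $A(\Lambda)$ is group-like.

Let $\fm$ be the augmentation ideal of $\Lambda$. Then $G(\Lambda)$ is the fibre of
\[
 A(\Lambda)\to\Oi(E(Z)\ten\fm)_1[m],\qquad g\mapsto g^*\lambda-\lambda,
\]
so $G$ also preserves those fibre products. For $\Lambda=\Z\oplus V$, Lemma \ref{cartan} shows that this map is obtained by tensoring $V$ with
\[
 \Gamma(Z,\bT_Z)_w\xrightarrow{v\mapsto\iota_vd\lambda}\Gamma(Z,\bL_Z)_{w+1}[m]\to E(Z)_{w+1}[m].
\]
The first arrow is an equivalence by Lemma \ref{liouville}. The fibre of the second is $\Gamma(Z,\cO)_{w+1}[m]$, which we include by $-d$.
\end{proof}

Write $\cP(X,n)/F^{w+2}:=\MC_w(G)$. For $p=w+1$ we have $\g_w[2-(s+1)w]=\Pol^p(X,n)[n+3]$, so Lemma \ref{mclemma} and Proposition \ref{lie} give:

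\begin{theorem}\label{tower}
We have $\cP(X,n)\simeq\lim_p\cP(X,n)/F^p$, with $\cP(X,n)/F^2=*$. For each $p\ge2$ there is a fibre sequence
\[
 \cP(X,n)/F^{p+1}\to\cP(X,n)/F^p\to\Oi\Pol^p(X,n)[n+3].
\]
\end{theorem}

\begin{definition}
The \emph{bivector} $\pi_2$ of $\pi\in\cP(X,n)$ is its image in $\cP(X,n)/F^3=\Oi\Pol^2(X,n)[n+2]$. Its polarisation $\bar d\pi_2$ is a map $\pi_2^{\sharp}\co\bL_X[n]\to\bT_X$. We call $\pi$ \emph{non-degenerate} if this is an equivalence, and write $\cP(X,n)^{\nondeg}$ for the union of the non-degenerate components.
\end{definition}

\subsection{Shifted pre-symplectic structures}

\subsubsection{The de Rham complex}

Consider the mixed complex $\cB:=\Gamma(X^H,\cO)$. By Lemmas \ref{functions} and \ref{loops}, $\cB_p=\Gamma(X,S^p(\bL_X[s]))$, and $\epsilon\co\cB_0[s]\to\cB_1$ is the universal derivation.

\begin{definition}
Set $F^p\DR(X):=(\cB_{\ge p})^H_0$ and $\PreSp(X,n):=\Oi F^2\DR(X)[n+2]$. The polarisation $\bar d\omega_2$ of the leading term of $\omega\in\PreSp(X,n)$ is a map $\omega_2^{\sharp}\co\bT_X\to\bL_X[n]$. Let $\Sp(X,n)$ be the union of the components on which this is an equivalence.
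\end{definition}

For $s=-1$, $\DR$ is the derived infinitesimal cohomology of \cite{TV}. For $s=1$ we recover the usual closed forms, by the following version of a result of \cite{MRT,Rak}.

\begin{lemma}
For $s=1$, $F^{\bullet}\DR(X)$ is the limit over affines $U\to X$ of the Hodge-completed derived de Rham complexes of $U/R$, with their Hodge filtrations.
\end{lemma}
\begin{proof}
The filtration is complete, with $\gr^p=\Gamma(X,\ext^p\bL_X)[-p]$. These pieces satisfy Lemma \ref{descent}, and on affines they preserve sifted colimits. It thus suffices to give a natural identification for polynomial rings $A$.

There the filtered complex lies in the heart of the Beilinson $t$-structure. It is therefore naturally the cochain complex $(\Omega^{*}_A,\epsilon)$ with its brutal filtration \cite[Theorem 5.4]{BMS}. The coaction is multiplicative, so $\epsilon$ is a square-zero derivation of $\pi_*\cB=\Omega^*_A$ extending $d\co A\to\Omega^1_A$. Hence it is the de Rham differential.
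\end{proof}

\subsubsection{Invariant one-forms on the loop space}

Write $P\xrightarrow{i}\Omega\xrightarrow{q}Q$ for the triangle of graded complexes
\[
 \Gamma(X^H,\bL_X)\to\Gamma(X^H,\bL_{X^H})\to\Gamma(X^H,\bL_{X^H/X}).
\]
Here $\Omega$ is a mixed complex, and $P_p=\Gamma(X,S^p(\bL_X[s])\ten\bL_X)=Q_{p+1}[-s]$.

\begin{lemma}\label{cofree}
The maps $q\epsilon i\co P_p[s]\to Q_{p+1}$ are equivalences, and for $p=1$ this map is the identity up to sign. Consequently the map $\Omega\to\bD\ten Q$ of mixed complexes adjoint to $q$ is an equivalence.
\end{lemma}
\begin{proof}
These maps are defined and natural for all prestacks with deformation theory. By Lemma \ref{descent} we may take $X$ affine, and then reduce to $X=\Spec R[x_1,\ldots,x_r]$ with $R$ polynomial over $\Z$.

Now $\cB$ is freely generated by the $x_k$ and the elements $y_k=\epsilon x_k$. As $\cB$-modules, $P$ is free on the $dx_k$ and $Q$ is free on the $dy_k$. On homotopy groups, $\epsilon$ satisfies the Leibniz rule and commutes with $d$, so
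\[
 \epsilon(b\,dx_k)=\epsilon(b)\,dx_k\pm b\,dy_k.
\]
Thus $q\epsilon i(b\,dx_k)=\pm b\,dy_k$ with the Koszul sign, and this is an isomorphism. For $p=1$ both sides are concentrated in degree $2s$, so the formula determines the natural transformation.

Finally, in weight $p$ the adjoint map is $(q,q\epsilon)\co\Omega_p\to Q_p\oplus Q_{p+1}[-s]$. On fibres over $Q_p$ it induces $q\epsilon i$.
\end{proof}

\begin{proposition}\label{key}
There is a canonical equivalence
\[
 F^2\DR(X)[n+2]\simeq E(X^H)^H_1[m].
\]
If $\omega$ corresponds to $\theta$, and $\theta_1\in E(X^H)_1[m]$ is the form underlying $\theta$, then $c(\theta_1)=\pm\bar d\omega_2$ in $\Gamma(X,\bL_X\ten\bL_X)[n]$.
\end{proposition}
\begin{proof}
By Lemma \ref{cofree}, the composite $\Omega^H_1\to\Omega_1\to Q_1$ is an equivalence. The map $qd=\bar d\co\cB_1\to Q_1$ is also an equivalence. Hence
\[
 E(X^H)^H_1[-1]=\fib(\cB^H_1\to\Omega^H_1)\simeq\fib(\cB^H_1\to\cB_1)=(\cB_{\ge2})^H_1=F^2\DR(X)[s+1].
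\]
Since $m+s=n$, this is the first claim.

For the second, choose strict models for $\cB$ and for $\bar d\co\cB\to Q$, and replace $\Omega$ with $\bD\ten Q$. Then $\Omega_p=Q_p\oplus Q_{p+1}[-s]$, with
\[
 \delta(a,b)=(\delta a,-\delta b),\qquad\epsilon(a,b)=(b,0),\qquad d=(\bar d,\bar d\epsilon).
\]
Given a cocycle $\omega=\sum_{p\ge2}\omega_p$, set $\alpha_p:=(0,\bar d\omega_{p+1})$ for $p\ge1$. The equations $\delta\omega_{p+1}+\epsilon\omega_p=0$ give $(\delta+\epsilon)\alpha=d\omega$. Moreover $q\alpha_1=0$, so the pair $(\omega,\alpha)$ represents $\theta$.

Its weight $1$ component is $(0,\alpha_1)$. Now $\alpha_1$ comes from an element $\beta$ of $P_1=\fib(q)_1$ with $q\epsilon i\beta=\bar d\omega_2$. Lemma \ref{cofree} gives $\beta=\pm\bar d\omega_2$, and $c(\theta_1)=\pm cj(\beta)=\pm\beta$ by Lemma \ref{weightone}.
\end{proof}

\subsection{The equivalence}

\begin{definition}
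Let $\Fol(X)$ be the $\infty$-category of graded prestacks $W\to X$ of the form $\bV(N')$ with $N'$ perfect, equipped with a graded $H$-action on $W$. Morphisms are graded $H$-equivariant maps whose underlying graded maps lie over $X$.

Let $\cI(X,n)$ be the space of pairs $(W,\theta)$ with $W\in\Fol(X)$ and $\theta\in E(W)^H_1[m]$. We call these \emph{isotropic foliations}. Such a pair is \emph{Lagrangian} if the tensor $c(\theta_1)\in\Gamma(X,N'\ten\bL_X)[m]$ defines an equivalence $N\to N'$.
\end{definition}

The functor $(-)^H$ is right adjoint to the functor forgetting $H$-actions. The projection $W\to X$ therefore lifts uniquely to an equivariant map $W\to X^H$, which we call the \emph{anchor}. In other words, $X^H$ is terminal in $\Fol(X)$.

\begin{lemma}\label{lagrangian}
The map $\cP(X,n)\to\cI(X,n)$ is an equivalence onto the components of Lagrangian pairs. A Poisson structure is non-degenerate if and only if its anchor is an equivalence.
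\end{lemma}
\begin{proof}
For $W=\bV(N')$, Lemmas \ref{functions} and \ref{weightone} show that $f\mapsto f^*\lambda$ is an equivalence
\[
 \map^{\gr}_X(W,Z)\simeq\map(N,N')\xrightarrow{j}\Oi E(W)_1[m].
\]
Thus $\cI(X,n)$ is unchanged if we add to the data a graded map $f\co W\to Z$ over $X$ and a path $f^*\lambda\simeq\theta_1$. The pair is Lagrangian precisely when $f$ is an equivalence. The space of graded prestacks over $X$ with an equivalence to $Z$ is contractible, and the remaining data are those of Definition \ref{poissdef}.

Now take $\pi\in\cP(X,n)$. The action map $H\by Z\to Z$ is adjoint to a section of $Z^H=\bV(\bL_Z[s])$, that is, to a vector field. By Proposition \ref{lie} and the description of $\MC_1$, this vector field is $v_{\pi_2}$. The anchor is the composite $Z\to Z^H\to X^H$, so it is given by the image of $v_{\pi_2}$ in
\[
 \Gamma(Z,\bT_X)_1[-s]=\Hom_{\cO_X}(\bL_X[s],N).
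\]
Project the equation $\iota_{v_{\pi_2}}d\lambda=-d\pi_2$ to $\bL_{Z/X}$. Lemma \ref{liouville} then shows that this image is $\pm\bar d\pi_2$. The anchor is therefore the linear map given by a shift of $\pm\pi_2^{\sharp}$.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be any animated commutative ring, and let $X$ be a prestack over $R$ with deformation theory and perfect cotangent complex; for instance, $X$ may be any derived Artin stack locally of finite presentation. For every $n\in\Z$ and for either sign $s$, there is a canonical equivalence
\[
 \Sp(X,n)\simeq\cP(X,n)^{\nondeg}.
\]
\end{theorem}
\begin{proof}
Since $X^H$ is terminal, the objects of $\Fol(X)$ whose anchor is an equivalence form a contractible space. The isotropic foliations with this property therefore form the space $\Oi E(X^H)^H_1[m]$. By Proposition \ref{key} this is $\PreSp(X,n)$, and the Lagrangian pairs in it form $\Sp(X,n)$.

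By Lemma \ref{lagrangian}, the Lagrangian pairs whose anchor is an equivalence also form $\cP(X,n)^{\nondeg}$. So both spaces are the same union of components of $\cI(X,n)$.
\end{proof}

\begin{example}
Let $R$ be discrete, let $s=1$, and let $K$ be a smooth affine group scheme over $R$ with Lie algebra $\mathfrak k$. Then
\[
 \Pol^p(BK,2)=\Gamma(BK,S^p\mathfrak k)[-2p],\qquad \gr^p\DR(BK)=\Gamma(BK,S^p(\mathfrak k^{\vee}))[-2p].
\]
The obstruction spaces of Theorem \ref{tower} are contractible for $p\ge3$, so $\cP(BK,2)$ is the set $(S^2\mathfrak k)^K$. Likewise $\PreSp(BK,2)=(S^2(\mathfrak k^{\vee}))^K$. Theorem \ref{main} thus matches invariant quadratic forms on $\mathfrak k$ and on $\mathfrak k^{\vee}$ whose polar forms are perfect. When $2$ is not invertible, these differ from symmetric bilinear forms.
\end{example}

\begin{example}\label{different}
The two signs cannot be mixed. Take $X=\Spec\mathbb F_p[x,y]$ over $\mathbb F_p$, and $n=0$. For $s=1$, the space $\Sp(X,0)$ is discrete. For $s=-1$, $\DR(X)$ is infinitesimal cohomology \cite[Theorem 3.2]{TV}, so $\mathrm H^0\DR(X)=\mathbb F_p$. The quotient $\DR(X)/F^2$ is $\cO\xrightarrow{d}\Omega^1$. The boundary of $x\,dy$ is a symplectic structure, and the boundary of $x^p$ is a non-zero element of $\mathrm H^1F^2\DR(X)=\pi_1\Sp(X,0)$. Hence $\cP(X,0)^{\nondeg}$ is not discrete for $s=-1$.
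\end{example}

\section{Comparison with existing definitions}\label{compsn}

\subsection{Poisson structures on smooth schemes}

\begin{proposition}\label{classical}
Let $X$ be a smooth scheme over any discrete ring $R$, and let $s=1$. Then $\pi\mapsto\pi_2$ identifies $\cP(X,0)$ with the set of bivectors in $\mathrm H^0(X,\ext^2\bT_X)$ whose bracket satisfies the Jacobi identity.
\end{proposition}
\begin{proof}
Here $Z$ is a derived scheme with the same underlying space as $X$, and $\pi_*\cO_Z=\ext^*\bT_X$. We have $\g_w=\Gamma(X,\ext^{w+1}\bT_X)[w]$. By Lemma \ref{square} and \eqref{tot}, the groups $G^j_w$ are discrete, $G^j=G^j_j$, and
\[
 \ker(G^j_w\to G^j_{w-1})=\mathrm H^0(X,\ext^{w+1}\bT_X)\ten\ext^w\Z^j.
\]
Thus $\cP(X,0)=\Tot BG^{\bullet}$ is the set of $1$-cocycles in $G^1=\mathrm H^0(X,\ext^2\bT_X)$.

Infinitesimal automorphisms preserve open subsets, so $G^j$ acts on the sheaf of algebras
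\[
 \pi_*(\cO_Z\ten\bD^{\ten j})=\ext^*\bT_X\ten\ext^*(e_1,\ldots,e_j).
\]
In \'etale coordinates $x_k$ with dual generators $\xi_k$, we have $\lambda=\sum\xi_k\,dx_k$. Hence $v_h(x_k)=\pm\partial h/\partial\xi_k$ and $v_h(\xi_k)=\pm\partial h/\partial x_k$, and $v_h$ is the Schouten bracket with $h$, up to sign. In particular $h\mapsto v_h$ is injective in positive weights. An element of $G^j$ with leading term $h$ in the $w$th kernel acts as $1+v_h$, modulo terms of degree $>w$ in the $e_k$. The action is therefore faithful.

A bivector $\pi$ acts as $1+ev_{\pi}$, so it is a cocycle if and only if
\[
 (1+e_1v_{\pi})(1+e_2v_{\pi})=1+(e_1+e_2)v_{\pi},
\]
that is, if and only if $v_{\pi}^2=0$. Now $(v_{\pi}^2f)(dg,dh)$ is the Jacobiator of $f,g,h$, up to sign. Conversely, if the Jacobi identity holds, then $v_{\pi}$ is the Chevalley--Eilenberg differential of the Lie algebroid $\Omega^1_X$, and so has square zero.
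\end{proof}

\subsection{Poisson structures on derived affines over \texorpdfstring{$\Q$}{Q}}

Let $R$ be a connective CDGA over $\Q$. Let $A$ be an $R$-CDGA which is free, as a graded algebra, on finitely many generators of non-negative chain degree. In \cite[Definition 1.5]{Pri}, the space of Poisson structures on $A$ is the Maurer--Cartan space $\underline{\MC}$ of the pro-nilpotent DGLA
\[
 F^2\widehat{\Pol}(A,n)[n+1]=\prod_{p\ge2}S^p_A(\bT_A[-n-1])[n+1],
\]
with the Schouten bracket. As there, we write $\sigma(h)=(p-1)h$ for a $p$-vector $h$.

\begin{proposition}\label{affine}
For either sign $s$, we have $\cP(\Spec A,n)\simeq\underline{\MC}(F^2\widehat{\Pol}(A,n)[n+1])$, compatibly with the towers.
\end{proposition}
\begin{proof}
The prestack $Z$ is represented by the finitely generated graded CDGA $B=\bigoplus_pS^p_A(\bT_A[-m])$, and $\lambda$ by a strict one-form. Consider the map
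\[
 \Der(B)\oplus B[m]\to\Omega^1_B[m],\qquad(v,f)\mapsto L_v\lambda-df=\iota_vd\lambda+d(\iota_v\lambda-f).
\]
It is surjective because $d\lambda$ is strictly non-degenerate. Its kernel $\fp$ is a sub-DGLA of $\Der(B)\ltimes B[m]$. We have $\iota_{v_h}\lambda=ph$ for $h\in B_p$, and $v_h$ is the Schouten bracket with $h$. Since $\sigma$ is a derivation of that bracket, $h\mapsto(v_h,\sigma(h))$ is an isomorphism from the Schouten DGLA $B[m]$ to $\fp$. Its inverse is $(v,f)\mapsto\iota_v\lambda-f$.

For a finite test ring $\Lambda$, model $\Lambda\ten\Q$ by a graded CDGA $\Q\oplus\fm$. The loop group of $\underline{\MC}((\fp\ten\fm)_0)$ is the simplicial group
\[
 \exp\mathrm Z^0\bigl((\fp\ten\fm)_0\ten\Omega^*(\Delta^{\bullet})\bigr).
\]
Its simplices are graded automorphisms $g$ of $B\ten\Lambda\ten\Omega^*(\Delta^{\bullet})$, equipped with primitives of $g\lambda-\lambda$. It therefore maps naturally to $G(\Lambda)$. On tangent complexes this map is the inclusion of the kernel $\fp$ in the homotopy fibre of the surjection above. It is thus an equivalence of graded formal groups, by Lemma \ref{square}.

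Observation $(*)$ now identifies $\MC_w(G)$ with $\Tot_{j,i}\underline{\MC}((\fp\ten\fm^{j,i}_{[w]})_0)$. The functor $\underline{\MC}$ commutes with this totalisation, as one sees one weight at a time (cf.\ \cite{Hin}). The cohomology of the Thom--Whitney algebra of $\Lambda^{\bullet,\bullet}\ten\Q$ is the Ext algebra of an exterior algebra on one generator. So the Thom--Whitney algebra is quasi-isomorphic to $\Q[u]$, with $u$ of weight $-1$ and cochain degree $s+1$. Since $s+1$ is even, the weight $0$ part $\prod_{w\ge1}u^w\fp_w$ is the DGLA $F^2\widehat{\Pol}(A,n)[n+1]$.
\end{proof}

\begin{remark}
In this model the action is given by $[\pi,-]$, the anchor is the contraction map $\mu(-,\pi)$ of \cite[\S 1.3]{Pri}, and the lift of $\lambda$ has function component $\sigma(\pi)$. In Proposition \ref{key}, the function component of $\theta$ is $\omega$. Up to sign conventions, Theorem \ref{main} thus specialises to Pridham's compatibility relation $\mu(\omega,\pi)\simeq\sigma(\pi)$, a form of the Legendre transformation of \cite{KV}.
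\end{remark}

\subsection{Poisson structures on derived Artin stacks in characteristic \texorpdfstring{$0$}{0}}

Let $R=k$ be a field of characteristic $0$, let $s=1$, and let $X$ be a derived Artin stack locally of finite presentation. By a \emph{thickening} we mean a map $X\to Y$, locally almost of finite presentation, such that $X_{\mathrm{dR}}\simeq Y_{\mathrm{dR}}$ and $Y$ is convergent, with deformation theory and perfect cotangent complex. We use two results.
\begin{itemize}
\item[(F)] Let $U$ be a finitely presented derived affine. The relative de Rham algebra of $U/Y$ gives an anti-equivalence from thickenings $U\to Y$ to graded mixed CDGAs $B$ with $B_0=\cO(U)$ which are freely generated over $B_0$ by a perfect module $B_1$. This combines the main theorems of \cite{BMN} and \cite{Fu1}; see \cite[\S 3]{Tom1}.
\item[(T)] The space $\mathrm{Pois}(X,n)$ of \cite{CPTVV} is equivalent to the space of thickenings $X\to Y$ with an $(n+1)$-shifted Lagrangian structure \cite[Theorem 2]{Tom2}.
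\end{itemize}
To a thickening we associate the object
\[
 W_Y:=X^H\by_{Y^H}Y\simeq\bV(\bL_{X/Y}[1])
\]
of $\Fol(X)$. Its functions form the relative de Rham algebra, and the projection $W_Y\to Y$ is $H$-invariant.

\begin{lemma}\label{thick}
The functor $Y\mapsto W_Y$ is an equivalence from the space of thickenings of $X$ to the space of objects of $\Fol(X)$. Moreover $\Gamma(Y,M)\simeq\Gamma(W_Y,M)^H_0$ for $M$ perfect on $Y$.
\end{lemma}
\begin{proof}
First let $X=U$ be affine. Graded maps $T\to\bV(N')$ are graded CDGA maps $\bigoplus_pS^pN'\to\Gamma(T,\cO)$. Taking $T=H^j\by W$ and totalising over $j$, we see that $\Gamma(-,\cO)$ identifies $\Fol(U)^{\mathrm{op}}$ with the category of CDGAs in (F). So $Y\mapsto W_Y$ is an equivalence of $\infty$-categories.

Let $Y'$ be the total space of $M$, completed along the zero section. Sections of $Y'\to Y$ under $U$ form the space $\Oi\fib(\Gamma(Y,M)\to\Gamma(U,M))$. By the adjunction defining $(-)^H$, sections of $W_{Y'}\to W_Y$ in $\Fol(U)$ form the space $\Oi\fib(\Gamma(W_Y,M)^H_0\to\Gamma(U,M))$. Full faithfulness, applied to all shifts of $M$, gives the second claim.

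In general, write $X$ as a colimit of finitely presented affines $U$. Set $Y_U=Y\by_{X_{\mathrm{dR}}}U_{\mathrm{dR}}$ and $W_U=W\by_{X^H}U^H$, so that $W_{Y_U}=(W_Y)_U$. Since $X_{\mathrm{dR}}=\colim U_{\mathrm{dR}}$, thickenings of $X$ are compatible systems of thickenings of the $U$. If $W=\bV(N')$, then $W_U$ is $\bV$ of an extension of $\bL_{U/X}[1]$ by $N'$. Lemma \ref{descent} therefore gives
\begin{equation}\label{wdescent}
 \Gamma(W,M)\simeq\lim_U\Gamma(W_U,M)
\end{equation}
for $M$ quasi-coherent on $X$, and the second claim follows for $X$.

It remains to show that objects of $\Fol(X)$ are compatible systems of objects of the $\Fol(U)$. If we forget the action, the anchor $W\to X^H$ is the fibre of a linear map $X^H\to\bV(K)$. This amounts to a perfect complex $K$ with a map $K\to\bL_X[1]$, and such data descend by Lemma \ref{descent}.

An equivariant structure on $W\to X^H$ is a descent datum over the action groupoid $H^{\bullet}\by X^H$. Its terms are pullbacks of $W$ along vertex maps. So it suffices to show that mapping spaces between these pullbacks are limits of the corresponding spaces over the $U$. Such a map is a graded lift to $W$ of a given map $g\co H^j\by W\to X^H$, that is, a nullhomotopy of a given element of $\Gamma(H^j\by W,g^*K^{\vee})_1$. The weights of the test rings give this complex a finite filtration, with pieces $(\bD^{\ten j})_{-w}\ten\Gamma(W,K^{\vee})_{1+w}$. Now apply \eqref{wdescent}.
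\end{proof}

\begin{proposition}\label{stacks}
There is an equivalence $\cP(X,n)\simeq\mathrm{Pois}(X,n)$.
\end{proposition}
\begin{proof}
Fix a thickening $Y$, and set $W=W_Y$. By (T) and Lemmas \ref{lagrangian} and \ref{thick}, it suffices to identify Lagrangian structures on $X\to Y$ naturally with Lagrangian elements $\theta\in E(W)^H_1[n-1]$.

Apply Lemma \ref{cofree} over each affine mapping to $Y$, and take the limit. This shows that $\Gamma(W,\bL_{W/Y})$ is cofree on $\Gamma(W,\bL_{W/X})$. The latter vanishes in weight $0$, so $\Gamma(W,\bL_{W/Y})^H_0=0$. Lemma \ref{thick}, for $M=\cO_Y$ and $M=\bL_Y$, now gives $E(Y)\simeq E(W)^H_0$. Since $E(W)_0=E(X)$, we obtain
\[
 \fib(E(Y)\to E(X))\simeq E(W)^H_1[-2].
\]

The Gauss--Manin filtration on $\DR(X)$ is complete, with pieces $\Gamma(W,\ext^p\bL_Y)^H_0[-p]$. Hence Lemma \ref{thick} also gives $\DR(Y)\simeq\DR(X)$. As $\DR/F^2=E[-1]$, it follows that
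\[
 \fib\bigl(F^2\DR(Y)\to F^2\DR(X)\bigr)[n+3]\simeq\fib(E(Y)\to E(X))[n+1]\simeq E(W)^H_1[n-1].
\]
Elements of the left-hand side are the $(n+1)$-shifted isotropic structures on $X\to Y$.

We must compare the two non-degeneracy conditions. Each is defined by a map
\[
 \cone(E(Y)\to E(X))\to\Gamma(X,\bL_{X/Y}\ten\bL_X).
\]
The first takes the underlying isotropic two-form, and the second takes $c(\theta_1)$. Both maps are natural for arbitrary morphisms $X\to Y$ of prestacks with deformation theory. Apply Lemma \ref{descent} to $X=\colim X\by_YV$, indexed by affines $V\to Y$, and then to each $X\by_YV$. This reduces the comparison to morphisms of affines, and hence to polynomial rings. There the first map sends $a\,db$ to $\pm(\bar da\ten db-\bar db\ten da)$. So does the second, because
\[
 \epsilon(a\,db)=\epsilon(a)\,db+a\,d\epsilon(b)\equiv\epsilon(a)\,db-\epsilon(b)\,da
\]
modulo exact forms. The two tensors therefore agree up to sign.

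Finally, if this tensor is a perfect pairing, then the two-form on $Y$ is non-degenerate along $X$. It is then non-degenerate on $Y$, since every field-valued point of $Y$ comes from $X$.
\end{proof}

\begin{remark}
For degenerate structures on Artin stacks, we have compared with the model of \cite{CPTVV}, and not directly with the stacky CDGA model of \cite[\S 3]{Pri}. The non-degenerate part of the latter agrees with ours over any base containing $\Q$, since both are equivalent to $\Sp(X,n)$.
\end{remark}

\end{document}
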